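\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Pro}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vt}{\vartheta}
\newcommand{\bA}{\bar A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title{Lower tails for large cliques in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the lower-tail large-deviation problem for the number $X$ of copies of $K_r$ in $G(n,p)$ when $r$ is a sufficiently large constant. Given $p_0<1$, $r\ge r_0(p_0)$ and $\eta\in[0,1)$, we find the asymptotics of $\log\Pro[X\le\eta\E X]$ at every density $p\le p_0$ for which $\E X\to\infty$. This includes the critical window, and it includes constant $p$, where to our knowledge the variational problem of Chatterjee and Varadhan had not been solved for any non-bipartite graph.

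We also determine the typical structure of the conditioned graph above the critical window. Triangles in sparse random graphs have two phases, but large cliques have three. Between the homogeneous phase and the Tur\'an-like phase with $r-1$ parts there is a phase with a small additional part. One of the two transitions is of first order and the other is of second order. The proofs use no computer assistance.
\end{abstract}

\section{Introduction}

How unlikely is it that the random graph $G(n,p)$ contains at most an $\eta$ fraction of its expected number of cliques $K_r$, and what does the graph look like when this happens? Write $X$ for the number of copies of $K_r$ and $\mu=\binom nrp^{\binom r2}$ for its mean. The answer depends on how $p$ compares with $n^{-2/(r+1)}$, the density at which $\mu$ is comparable to the number of edges. We first recall what is known below, above and at this density.

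When $p\ll n^{-2/(r+1)}$, the logarithm of the lower-tail probability is asymptotically that of a Poisson variable~\cite{Janson,JW}. For triangles there are much finer results in parts of this range. Stark and Wormald~\cite{SW} estimate $\Pro[X=0]$ within a factor $1+o(1)$, and Lintott, Perkins and Yap~\cite{LPY} do the same for each point probability in the lower tail when $p=o(n^{-2/3})$.

When $p\gg n^{-2/(r+1)}$, even the logarithm has in general been known only as the value of an infinite-dimensional optimization problem. A \emph{graphon} is a symmetric measurable function $W:[0,1]^2\to[0,1]$, and its $K_r$-density is
\[
t(W)=t(K_r,W)=\int_{[0,1]^r}\prod_{i<j}W(x_i,x_j)\,dx .
\]
Let $I_p(x)=x\log\frac xp+(1-x)\log\frac{1-x}{1-p}$. For $v\in[0,1]$ put $J_p(v)=I_p(pv)/I_p(0)$, and let $J_0(v)=v\log v-v+1$ be the limit as $p\to0$. The problem is
\begin{equation}\label{eq:Phi}
\Phi_p(\eta)=\min\Big\{\int J_p(W)\ :\ t(W)\le\eta\Big\},
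\end{equation}
and we call $\int J_p(W)$ the \emph{cost} of $W$. For fixed $\eta\in(0,1)$,
\begin{equation}\label{eq:meanfield}
-\log\Pro[X\le\eta\mu]=(1+o(1))\binom n2I_p(0)\,\Phi_p(\eta).
\end{equation}
This is due to Chatterjee and Varadhan~\cite{CV} for constant $p$, and to Kozma and Samotij~\cite{KS} for $n^{-2/(r+1)}\ll p\ll1$; see~\cite[Section 2]{Chin} for the passage to graphons in the latter range.

Zhao~\cite{Zhao} began the study of~\eqref{eq:Phi}. He showed that the constant graphon is optimal when $\eta$ is close to $1$ and is not optimal when $\eta$ is close to $0$. In the sparse limit $p=0$, Chin~\cite{Chin} proved, for every non-bipartite graph, that the constant stops being optimal at a single first-order transition. His argument does not locate the transition or identify the minimizers beyond it. For triangles and $p=0$, Huang and Li~\cite{HL} solved the problem completely: every minimizer is constant or has two equal blocks. Their proof builds on a computer-assisted theorem of Kwan and Pham~\cite{KP}, whose work also yields a two-valued Tur\'an-like minimizer for each clique when $p=0$ and $\eta$ is sufficiently small. We know of no complete solution for any larger clique, or for any clique at constant $p$.

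The critical window $p=cn^{-2/(r+1)}$ was first entered by Jenssen, Perkins, Potukuchi and Simkin~\cite{JPPS1,JPPS2}. They found the rate function for small $c$ and showed that $K_r$-freeness has at least one phase transition in $c$. For triangles they conjectured that the transition is unique and of first order, and they asked about larger cliques. Kwan and Pham~\cite{KP} gave a variational formula in the whole window, obtained independently for $\eta=0$ in~\cite{JPPS3}, and they solved it for triangle-freeness.

In this paper we solve these variational problems for all sufficiently large $r$, in the dense and sparse cases at once. The triangle results suggest that every minimizer should be constant or have $r-1$ equal blocks. This turns out to be false.

\subsection{Main results}

For $a,b,u,z,\zeta\in[0,1]$, let $B(a,b,u,z,\zeta)$ be the following graphon. There are $r-1$ parts of measure $(1-\zeta)/(r-1)$, with value $a$ inside each part and $b$ between different parts. There is one additional part of measure $\zeta$, with value $z$ inside it and $u$ between it and the rest. When $\zeta=0$ we write $B(a,b)$. The constant graphons are those of the form $B(a,a)$.

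Let $\psi_\eta(t)=t-\eta+\eta\log(\eta/t)$ for $t>\eta$, and $\psi_\eta(t)=0$ for $t\le\eta$. Our first result is a single formula for all densities.

\begin{theorem}\label{thm:rate}
For every $p_0\in(0,1)$ there is $r_0$ such that the following holds for each fixed $r\ge r_0$ and $\eta\in[0,1)$. If $p=p(n)\le p_0$ and $\mu\to\infty$, then
\begin{equation}\label{eq:rate}
-\log\Pro[X\le\eta\mu]=(1+o(1))\min_{B}\Big\{\binom n2\int I_p(pB)+\mu\,\psi_\eta(t(B))\Big\},
\end{equation}
where the minimum is over the graphons $B=B(a,b,u,z,\zeta)$.
\end{theorem}

The new content of Theorem~\ref{thm:rate} is the solution of~\eqref{eq:Phi}, which we state next. We identify graphons that agree up to null sets and measure-preserving relabeling. Let
\[
\beta_p=\sqrt{\frac{2(1-p)}p\log\frac1{1-p}},\qquad\beta_0=\sqrt2 .
\]

\begin{theorem}\label{thm:main}
Let $r\ge r_0(p_0)$ and $p\in[0,p_0]$. There are thresholds $0<\eta_2<\eta_1<1$ with the following properties.
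\begin{enumerate}
\item (Homogeneous phase) If $\eta_1<\eta<1$, the unique minimizer of~\eqref{eq:Phi} is constant.
\item (Intermediate phase) If $\eta_2<\eta<\eta_1$, the minimizer is unique and has the form $B(a,b,u,z,\zeta)$ with $\zeta>0$ and $0<a<u<b<1$. At $\eta=\eta_1$ there are exactly two minimizers, one of this form and one constant.
\item (Tur\'an phase) If $0<\eta\le\eta_2$, the minimizer is unique and has the form $B(a,b)$ with $0<a<b<1$.
\item (Transitions) The function $\Phi_p$ is real analytic on $(0,1)\setminus\{\eta_1,\eta_2\}$. Its derivative jumps at $\eta_1$. At $\eta_2$ its derivative is continuous and its second derivative jumps.
\item (Location) As $r\to\infty$, uniformly in $p\in[0,p_0]$,
\[
\log\frac1{\eta_1}\sim\frac{\beta_p}2\,r^{3/2}\qquad\text{and}\qquad\log\log\frac1{\eta_2}\sim\beta_p\sqrt r .
\]
\end{enumerate}
\end{theorem}

The parameters of the minimizers, and the exact thresholds, are determined by the equations~\eqref{eq:S1} and~\eqref{eq:S2} below. In the intermediate phase $a$, $1-b$ and $\zeta$ are exponentially small in $r$, while $1-u\sim\beta_pr^{-1/2}$.

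The minimizers also describe the conditioned graph. Let $W_G$ be the $\{0,1\}$-valued graphon of a graph $G$, and let $\delta_\square$ be the cut distance~\cite{Lovasz}.

\begin{theorem}\label{thm:structure}
Let $r\ge r_0(p_0)$. Suppose that $p\in(0,p_0]$ is constant, or that $n^{-2/(r+1)}\ll p\ll1$; in the second case apply Theorem~\ref{thm:main} with $p=0$. Fix $\eta\in(0,1)\setminus\{\eta_1\}$ and let $W$ be the minimizer. If $G$ is distributed as $G(n,p)$ conditioned on $\{X\le\eta\mu\}$, then $\delta_\square(W_G/p,W)\to0$ in probability.
\end{theorem}

Our last result concerns $K_r$-freeness in the critical window. Here the intermediate phase does not appear, and the behavior conjectured for triangles in~\cite{JPPS1} persists.

\begin{theorem}\label{thm:window}
Let $r$ be sufficiently large. For $c>0$ and $p=cn^{-2/(r+1)}$, let
\[
f(c)=-\lim_{n\to\infty}\frac{\log\Pro[X=0]}{\binom n2p}.
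\]
There is $c_*$ such that $f$ is real analytic on $(0,c_*)$ and on $(c_*,\infty)$, and $f'$ jumps at $c_*$. We have
\[
f(c)=\min_B\Big\{\int J_0(B)+\frac{2c^{\binom r2-1}}{r!}\,t(B)\Big\},
\]
where $B$ may be restricted to constants if $c\le c_*$, and to graphons $B(a,b)$ with $a<b$ if $c\ge c_*$. As $r\to\infty$, $c_*-1\sim\sqrt{2/r}$.
\end{theorem}

The constant was previously known to be optimal when $c^{\binom r2-1}\le e\,(r-2)!$, by~\cite{KP}. Theorem~\ref{thm:window} replaces the factor $e$ by its optimal value, which is $\exp(\Theta(r^{3/2}))$.

Our argument gives a very large $r_0$, and we have not tried to optimize it. Small cliques remain open, including triangles at constant $p$. Some dependence of $r_0$ on $p_0$ is necessary. For fixed $r$ and $p\to1$ we have $J_p(v)\to1-v$, and~\eqref{eq:Phi} becomes the clique density problem~\cite{LS,Razborov,Reiher}, whose solutions can have arbitrarily many parts.

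\subsection{Proof outline}

We first explain informally why there is an intermediate phase. Let $k=r-1$. The Tur\'an graphon $B(0,1)$ has no cliques and has cost $1/k$. There are two ways to lower this cost by spending a small allowance $\eta$ of cliques. Adding edges inside the parts saves an amount proportional to $\eta\log(1/\eta)$. Alternatively, we can add a few vertices joined to all parts with density $u=1-\Theta(k^{-1/2})$. These vertices are cheaper than the others, and the weight of each clique through one of them is reduced by the factor $u^k=e^{-\Theta(\sqrt k)}$. In the same units, this saves $\eta e^{\Theta(\sqrt k)}$. The constant graphon stops being optimal when $\log(1/\eta)$ is only of order $k^{3/2}$, and there the second strategy is much better than the first.

The proof has three steps. The first shows that a minimizer is either exactly constant or very nearly $\{0,1\}$-valued. Varying the edge weights and the vertex measure gives two identities. One says that all vertices have the same value of a suitably modified cost. Together they give an upper bound on the clique density at each vertex. We obtain a lower bound on the same quantity by building a clique one vertex at a time, with an estimate that is exact for the constant graphon. For a well-chosen starting vertex the two bounds are incompatible unless the minimizer is constant or is far from constant. The Moon--Moser inequality then shows that a minimizer far from constant is nearly $\{0,1\}$-valued.

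In the second step, a stability argument places a non-constant minimizer close to $B(0,1)$. Every vertex then nearly solves a system of $k$ equations, whose relevant solutions are the $k$ rows of the Tur\'an graphon and one constant row. Contraction estimates turn this into an exact block structure.

In the third step we solve the resulting equations in five parameters. The solutions form a single curve, which we compare with the constant graphon.

Several ingredients have earlier sources. Varying the vertex measure is the analytic form of Zykov symmetrization used by Razborov~\cite{Razborov} and Reiher~\cite{Reiher}. The rescaling of graphons, and the use of Jensen's inequality with a tangent line in the variable $\log W$, appear in~\cite{Zhao}. Lubetzky and Zhao~\cite{LZ} brought the generalized H\"older inequality to this subject. The proof of Lemma~\ref{lem:stability} is a weighted version of a standard stability argument for Tur\'an's theorem.

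\subsection{Notation}

We write
\[
k=r-1,\qquad N=\binom r2=\frac{kr}2,\qquad\kappa=\frac{k!}{k^k}=\frac{(k-1)!}{k^{k-1}}\ge e^{-k},
\]
and $|S|$ for the measure of a set $S$. The following is in force in Sections~\ref{sec:first}--\ref{sec:main}.

\begin{assumption}\label{ass}
The constant $p_0<1$ is fixed, $p\in[0,p_0]$, and $k$ is sufficiently large in terms of $p_0$. Asymptotic notation refers to $k\to\infty$, and implicit constants depend only on $p_0$. In particular, all estimates are uniform in $p$ and $\eta$.
\end{assumption}

Let $J=J_p$ and $\gamma=p/\log\frac1{1-p}\in[1-p_0,1]$, with $\gamma=1$ if $p=0$. Then
\[
J(0)=1,\qquad J(1)=J'(1)=0,\qquad J''(v)=\frac\gamma{v(1-pv)}\ge\gamma .
\]
Note that $J(v)\sim(1-v)^2/\beta_p^2$ as $v\to1$. Define
\[
\vt(v)=-vJ'(v),\qquad D=1-J-\vt,\qquad A=J+\frac\vt k,\qquad\phi(K)=\frac1{p+(1-p)e^{K/\gamma}}\quad(K\ge0).
\]
The following facts come directly from these formulas.
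\begin{itemize}
\item[(P1)] $J(v)=\Theta((1-v)^2)$ and $\vt(v)=\Theta(v\log(1/v))$. Hence $\vt^2=O(J)$ and $v(1-v)=O(\vt(v))$.
\item[(P2)] $D'(v)=\gamma/(1-pv)$, so $D$ is convex and increases from $0$ to $1$. Hence $D(v)\le v$, that is, $1-v\le J(v)+\vt(v)$.
\item[(P3)] There is $v_0=v_0(p_0)\in(0,1)$ such that $\vt'=-J'-D'\le-\gamma/2$ on $[v_0,1]$.
\item[(P4)] $A=(1-\frac1k)J+\frac1k(1-D)$ decreases from $1$ to $0$, with $-A'(v)=\Theta(\log(1/v)+1/k)$.
\item[(P5)] $\phi$ is the inverse of $-J'$. It satisfies $e^{-K/\gamma}\le\phi(K)=O(e^{-K})$ and $|\phi'|=O(\phi)$.
\end{itemize}

\subsection*{Organization}

Section~\ref{sec:first} derives the first-order conditions. Section~\ref{sec:dichotomy} shows that a minimizer is constant or nearly $\{0,1\}$-valued, and Section~\ref{sec:turan} finds the block structure in the second case. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorems~\ref{thm:rate}, \ref{thm:structure} and~\ref{thm:window} in Section~\ref{sec:prob}.

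\section{First-Order Conditions}\label{sec:first}

The minimum in~\eqref{eq:Phi} is attained, because the space of graphons is compact in the cut distance, $t$ is continuous, and the cost is lower semicontinuous~\cite{CV,Lovasz}. In Sections~\ref{sec:first}--\ref{sec:turan} we fix $\eta\in(0,1)$ and a minimizer $W$. We have $t(W)=\eta$, since otherwise $(1-\epsilon)W+\epsilon$ would be feasible and cheaper for small $\epsilon>0$. Put
\[
h=\int J(W),\qquad\theta=\int\vt(W),\qquad\lambda=\frac\theta\eta,\qquad\bA=\int A(W)=h+\frac\theta k,
\]
and define $w\in(0,1)$ by $J(w)=h$. The constant $\eta^{1/N}$ is feasible, and so is $B(a,1)$ for small $a>0$. Therefore
\begin{equation}\label{eq:basic}
\eta\le w^N,\qquad h<\frac1k,\qquad 1-w=O(k^{-1/2}).
\end{equation}

Let $T(x_1,x_2)$ be the integral over $x_3,\dots,x_r$ of the product of $W(x_i,x_j)$ over all pairs other than $\{1,2\}$. Put
\[
t_x=\int W(x,y)T(x,y)\,dy,\qquad\theta_x=\int\vt(W(x,y))\,dy .
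\]
Thus $t_x$ is the clique density at $x$, and $\int t_x\,dx=\eta$.

\begin{lemma}\label{lem:first}
We have $\lambda>0$, and the following hold.
\begin{enumerate}
\item[(i)] $W(x,y)=\phi(\lambda T(x,y))$ almost everywhere. In particular $\theta_x=\lambda t_x$ for almost every $x$.
\item[(ii)] $\int A(W(x,y))\,dy=\bA$ for almost every $x$.
\item[(iii)] $J(v)+\frac\lambda kv^k\,t(K_k,W)\ge\bA$ for every $v\in[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof set $J(v)=\vt(v)=0$ for $v>1$. Suppose that $W_\epsilon$ are symmetric kernels with values in $[0,2]$ such that $t(W_\epsilon)=\eta+\epsilon\dot t+o(\epsilon)$ and $\int\vt(W_\epsilon)\to\theta$ as $\epsilon\downarrow0$. Let $\alpha=(\eta/t(W_\epsilon))^{1/N}$. The graphon $\min\{1,\alpha W_\epsilon\}$ is feasible, and $J(\alpha v)=J(v)-(\alpha-1)\vt(v)+o(\epsilon)$ uniformly in $v\in[0,2]$. Hence
\begin{equation}\label{eq:variation}
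\int J(W_\epsilon)-h+\frac\lambda N\epsilon\dot t\ge-o(\epsilon).
\end{equation}

Take first $W_\epsilon=W+\epsilon\one_{\{W=0\}}$. Since $J'(0+)=-\infty$, we get $W>0$ almost everywhere. As $W\not\equiv1$, it follows that $\theta>0$. Next take $W_\epsilon=(1\pm\epsilon\one_E)W$ for a symmetric set $E$. This gives $\int_E\vt(W)=\lambda\int_EWT$, so $-J'(W)=\lambda T$, which is (i).

Now keep $W$ and replace the vertex measure by $(1\pm\epsilon g(x))\,dx$, where $g$ is bounded and has mean zero. After a change of variables this is again a graphon. Since $r/N=2/k$, inequality~\eqref{eq:variation} shows that $\int J(W(x,y))\,dy+\lambda t_x/k$ is constant almost everywhere. With (i), this gives (ii).

Finally, shrink the vertex measure by the factor $1-\epsilon$ and add a part of measure $\epsilon$ that is joined to everything with value $v$. The cost changes by $2\epsilon(J(v)-h)+o(\epsilon)$, and $\dot t=r(v^kt(K_k,W)-\eta)$. This gives (iii).
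\end{proof}

From now on, a \emph{vertex} is a point $x$ of the full-measure set on which (ii) holds and (i) holds for almost every $y$. We measure how far $W$ is from constant by the ratio
\[
\xi=\theta/\vt(w).
\]

\begin{lemma}\label{lem:upper}
We have $\xi\le1$, with equality only if $W$ is constant. Every vertex $x$ satisfies $\theta_x\le\vt(w)$ and $t_x\le w^N/\xi$.
\end{lemma}

\begin{proof}
Let $g$ be a $[0,1]$-valued function on a probability space, and define $v$ by $\int J(g)=J(v)$. By Jensen's inequality $\int g\ge v$, strictly unless $g$ is constant. By (P2), $\int D(g)\ge D(\int g)\ge D(v)$. Thus $\int\vt(g)\le\vt(v)$, strictly unless $g$ is constant. Taking $g=W$ proves the first claim, and so $\bA\le A(w)$.

Now take $g=W(x,\cdot)$. If $v\le w$, then Lemma~\ref{lem:first}(ii) gives $\theta_x=k(\bA-J(v))\le\vt(w)$. If $v>w$, then $\theta_x\le\vt(v)\le\vt(w)$ by (P3). Finally, $t_x=\eta\theta_x/\theta\le w^N/\xi$ by~\eqref{eq:basic}.
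\end{proof}

In particular $\theta=O(k^{-1/2})$, and $k\bA\le1+\theta$.

\section{Estimating the Clique Density of a Minimizer}\label{sec:dichotomy}

The aim of this section is the following dichotomy. Since $\vt$ vanishes only at $0$ and $1$, a small value of $\theta$ means that $W$ is nearly $\{0,1\}$-valued.

\begin{proposition}\label{prop:dichotomy}
If $W$ is not constant, then $\theta\le e^{-k^{1/4}/6}$ and $\eta\le e^{-\Omega(k^{3/2})}$.
\end{proposition}

Call a value $v$ \emph{light} if $v<e^{-k^{1/4}}$, and call a pair $(x,y)$ light if $W(x,y)$ is. Let $\ell(x)$ be the measure of the set of $y$ such that $(x,y)$ is light. Put $\omega=e^{-k^{1/4}/2}$. By (P1) and (P2),
\begin{equation}\label{eq:light}
\vt(v)\le\omega\quad\text{and}\quad A(v)\ge J(v)\ge1-\omega\qquad\text{for light }v.
\end{equation}
Let $s=-wA'(w)$, so that $0<s=O(k^{-1/2})$. We claim that
\begin{equation}\label{eq:tangent}
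A(v)\ge A(w)+s\log(w/v)\qquad\text{whenever $v$ is not light.}
\end{equation}
The right side is the tangent to $A$ at $w$ in the variable $\log v$. The second derivative of $A$ in this variable is $-(1-\frac1k)v\vt'(v)+O(1/k)$, which is positive on $[v_0,1]$ by (P3). This proves~\eqref{eq:tangent} for $v\ge v_0$. If $v<v_0$ is not light, the left side is at least $J(v_0)=\Omega(1)$ and the right side is $O(k^{-1/4})$.

We use~\eqref{eq:tangent} to bound the weight of a common neighborhood. Let
\[
\Gamma=\frac{A(w)-\bA}s=\frac{(1-\xi)\vt(w)}{ks}\ge0 .
\]

\begin{lemma}\label{lem:step}
Let $x_1,\dots,x_j$ be vertices and put $\sigma=\sum_i\ell(x_i)$. Let $S\subseteq[0,1]$ have measure $1-\nu$, where $\nu+\sigma<1$. Then
\[
\log\Big(w^{-j}\int_S\prod_{i=1}^jW(x_i,y)\,dy\Big)\ \ge\ j\Gamma+\frac{\sigma(1-\omega-s-j\bA)}{s(1-\nu-\sigma)}-\frac{\nu(s+j\bA)}{s(1-\nu-\sigma)} .
\]
\end{lemma}

\begin{proof}
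Choose $S'\subseteq S$ of measure exactly $m=1-\nu-\sigma$ such that no pair $(x_i,y)$ with $y\in S'$ is light. By Lemma~\ref{lem:first}(ii) and~\eqref{eq:light},
\[
\sum_{i=1}^j\int_{S'}A(W(x_i,y))\,dy\le j\bA-(1-\om)\sigma .
\]
Restrict the integral in the statement to $S'$, and apply Jensen's inequality and~\eqref{eq:tangent}. The logarithm is at least
\[
\log m+\frac1s\Big(jA(w)-\frac{j\bA-(1-\omega)\sigma}m\Big).
\]
The lemma follows from $\log m\ge-(\nu+\sigma)/m$.
\end{proof}

Given a vertex $x=x_1$ and sets $S_1,\dots,S_k$ of positive measure, choose $x_2,\dots,x_r$ in turn. The point $x_{j+1}$ is drawn from $S_j$ with density $\prod_{i\le j}W(x_i,\cdot)/Z_j$, where $Z_j$ is the normalizing constant. The product of these densities is $\prod_{i<j}W(x_i,x_j)/(Z_1\cdots Z_k)$, so
\begin{equation}\label{eq:process}
t_x\ge\E[Z_1\cdots Z_k].
\end{equation}
We write $\sigma_j=\sum_{i\le j}\ell(x_i)$. By~\eqref{eq:light}, every vertex has $\ell(x)\le\bA/(1-\omega)$.

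\begin{lemma}\label{lem:small}
If $h\le1/(2k)$, then $W$ is constant.
\end{lemma}

\begin{proof}
Here $k\bA\le1/2+o(1)$, so $\sigma_j<1$ and $1-\omega-s-j\bA>0$ for all $j\le k$. Take every $S_j=[0,1]$. Lemma~\ref{lem:step} and~\eqref{eq:process} give $t_x\ge w^Ne^{N\Gamma}$ for every vertex $x$. Since $\eta\le w^N$, we get $\Gamma=0$, that is, $\xi=1$.
\end{proof}

For the rest of the section we assume $h>1/(2k)$. Then $\log(1/w)$, $\vt(w)$ and $s$ are all $\Theta(k^{-1/2})$, and
\begin{equation}\label{eq:wN}
w^N=e^{-\Theta(k^{3/2})},\qquad N\Gamma=\Theta(k)\,(1-\xi).
\end{equation}
The second term in Lemma~\ref{lem:step} can now be negative in the last $O(\sqrt k)$ steps, and $\sigma_j$ could even reach $1$. We deal with both problems through the choice of the first vertices.

\begin{lemma}\label{lem:middle}
Fix $\xi_0\in(0,1)$, and let $k$ be sufficiently large in terms of $p_0$ and $\xi_0$. If $\xi\ge\xi_0$, then $W$ is constant.
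\end{lemma}

\begin{proof}
In this proof implicit constants may depend on $\xi_0$. Let $S=\{x:\theta_x\ge\xi_0\vt(w)/2\}$ and $\nu=1-|S|$. Lemma~\ref{lem:upper} gives $\xi\le1-\nu+\nu\xi_0/2$, and hence
\[
\nu\le2(1-\xi),\qquad 1-\nu\ge\xi_0/2 .
\]
By~\eqref{eq:light}, (P1) and Cauchy--Schwarz, the non-light pairs at any $x\in S$ contribute $\Omega(1/k)$ to $\int J(W(x,y))\,dy$. Lemma~\ref{lem:first}(ii) therefore gives $k\ell(x)\le1-\Omega(1)$ for $x\in S$. Every vertex has $k\ell(x)\le1+O(k^{-1/2})$.

Let $\ell^*$ be the essential supremum of $\ell$, and start from a vertex $x$ with $\ell^*/2\le\ell(x)\le\ell^*$. Take $S_j=S$ for $j\le j_0=\lceil k^{0.7}\rceil$, and $S_j=[0,1]$ for larger $j$. Almost surely,
\begin{equation}\label{eq:room}
1-\sigma_k=\Omega(k^{-0.3}),\qquad\text{and}\qquad1-\nu-\sigma_j\ge\xi_0/4\quad\text{for }j\le j_0 .
\end{equation}
So Lemma~\ref{lem:step} applies at every step. We sum its three terms over $j\le k$. The first terms sum to $N\Gamma$. The third terms occur only for $j\le j_0$, and their total size is
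\[
O\big(\nu(j_0+j_0^2k^{-1/2})\big)=O(k^{0.9})(1-\xi).
\]

We claim that the second terms have a nonnegative sum. Let $m=\lceil k(\omega+s+\theta)\rceil=O(\sqrt k)$, so that $1-\omega-s-j\bA\ge(k-m-j)/k$. The sum is at least
\[
\frac1{ks}\Big(P-\frac{m^2\sigma_k}{1-\sigma_k}\Big),\qquad\text{where }P=\sum_{j\le k-m}(k-m-j)\sigma_j .
\]
Let $L=\lceil k^{2/3}\rceil$. Since $\sigma_j$ is nondecreasing and $\sigma_1\ge\ell^*/2$, we have both $P=\Omega(k^2\ell^*)$ and $P=\Omega(L^2\sigma_{k-L})$. Hence
\[
\sigma_k\le\sigma_{k-L}+L\ell^*=O(k^{-4/3})P .
\]
With~\eqref{eq:room}, this gives $m^2\sigma_k/(1-\sigma_k)=O(k^{-1/30})P$, and the claim follows.

By~\eqref{eq:process} and~\eqref{eq:wN}, we conclude that $\log(t_x/w^N)\ge\Omega(k)(1-\xi)$. On the other hand, Lemma~\ref{lem:upper} gives $\log(t_x/w^N)\le\log(1/\xi)\le(1-\xi)/\xi_0$. Therefore $\xi=1$.
\end{proof}

For small $\xi$ we use two known inequalities. The first is the Moon--Moser bound~\cite{MM,LS}: if $U$ is a graphon with $\int(1-U)\le d\le1/k$, then
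\begin{equation}\label{eq:MM}
t(U)\ge\prod_{j=1}^k(1-jd).
\end{equation}
The second is Finner's generalized H\"older inequality~\cite{Finner}: for a bounded symmetric kernel $F\ge0$,
\begin{equation}\label{eq:Finner}
t(F)\le\Big(\int F^k\Big)^{r/2}.
\end{equation}

\begin{lemma}\label{lem:far}
There is $\xi_0=\xi_0(p_0)\in(0,1)$ such that $\xi\le\xi_0$ implies $\theta\le\omega^{1/3}$.
\end{lemma}

\begin{proof}
Suppose that $\xi\le\xi_0$ and $\theta>\omega^{1/3}$. Let $h_1$ be the integral of $J(W)$ over the non-light pairs. Since $\theta\le\omega+O(\sqrt{h_1})$, we have $h_1\ge4\omega$. Define $U=0$ on light pairs and $U=1-J(W)/2$ on the others. By~\eqref{eq:light},
\[
\int(1-U)\le h+\omega-h_1/2\le1/k-\omega .
\]
So~\eqref{eq:MM} gives $t(U)\ge\kappa k\omega\ge e^{-2k}$.

Choose $x_1,\dots,x_r$ independently and uniformly, and write $W_{ij}=W(x_i,x_j)$. Let $\cE$ be the event that no $W_{ij}$ is light and $\sum_{i<j}J(W_{ij})\le6k$. Outside $\cE$ the product of the values $U(x_i,x_j)$ is at most $e^{-3k}$. Hence $\Pro[\cE]\ge e^{-2k}-e^{-3k}$.

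Let $E=\{W<w^{1/4}\}$. Where $v_0\le W<w^{1/4}$ we have $\vt(W)=\Omega(\vt(w))$, and the set $\{W<v_0\}$ has measure at most $h/J(v_0)$. Thus $|E|=O(\xi_0+1/k)$. Let $\epsilon>0$ be a small constant, fixed below, and choose $\xi_0$ so that $e^{4/\epsilon}|E|\le1$. Let $Y$ count the pairs $i<j$ with $(x_i,x_j)\in E$. By~\eqref{eq:Finner},
\[
\E\,e^{4Y/(\epsilon k)}\le2^{r/2}\le e^k ,
\]
so $\Pro[Y\ge\epsilon k^2]\le e^{-3k}$. The event $\cE\cap\{Y<\epsilon k^2\}$ therefore has probability at least $e^{-3k}$.

On this event we bound $\sum_{i<j}\log(1/W_{ij})$. The pairs outside $E$ contribute at most $\frac N4\log(1/w)$. There are $O(k)$ pairs with $W_{ij}<v_0$, and they contribute $O(k^{5/4})$. Each remaining pair has $\log(1/W_{ij})=O(\sqrt{J(W_{ij})})$, so these pairs contribute $O(\sqrt\epsilon\,k^{3/2})$ by Cauchy--Schwarz. By~\eqref{eq:wN}, we can fix $\epsilon=\epsilon(p_0)$ so that the total is at most $\frac N2\log(1/w)$. Then $\eta\ge e^{-3k}w^{N/2}>w^N$, contradicting~\eqref{eq:basic}.
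\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
By Lemma~\ref{lem:small} we have $h>1/(2k)$, so the bound on $\eta$ follows from~\eqref{eq:basic} and~\eqref{eq:wN}. Take $\xi_0$ from Lemma~\ref{lem:far}. Lemma~\ref{lem:middle} gives $\xi<\xi_0$, and so $\theta\le\omega^{1/3}$.
\end{proof}

\section{Minimizers Close to the Tur\'an Graphon}\label{sec:turan}

Throughout this section $W$ is not constant, so the bounds of Proposition~\ref{prop:dichotomy} hold. Put $\Lambda=\kappa\lambda$. Define $u_*$ and $\Lambda_*$ by
\[
A(u_*)=\frac1k,\qquad\Lambda_*=\frac{\vt(u_*)}{u_*^k}.
\]
Since $kJ(u_*)=1-\vt(u_*)$, we have
\begin{equation}\label{eq:ustar}
1-u_*\sim\beta_pk^{-1/2},\qquad\log\Lambda_*\sim\beta_p\sqrt k .
\end{equation}

\subsection{Stability}

\begin{lemma}\label{lem:stability}
Let $\tau=\sqrt\theta+e^k\eta$. There is a partition of $[0,1]$ into sets $V_1,\dots,V_k$ of measure $1/k$ such that the corresponding complete $k$-partite graphon $W^0$ satisfies
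\[
\varepsilon:=\|W-W^0\|_1=O(k^2\tau).
\]
\end{lemma}

\begin{proof}
Note that $\tau$ is smaller than any power of $1/k$. The set $S=\{x:\theta_x\le\sqrt\theta\}$ has measure at least $1-\tau$. For $x\in S$, (P2) gives $\int(1-W(x,y))\,dy\le\bA+\theta_x\le1/k+2\tau$. Integrating one variable at a time,
\[
\int_{S^k}\prod_{i<j}W(x_i,x_j)\,dx\ge\prod_{j=0}^{k-1}\Big(1-\tau-j\Big(\frac1k+2\tau\Big)\Big)\ge\frac\kappa2 .
\]
Given $x_1,\dots,x_k$, put $F=\prod_jW(x_j,\cdot)$, $F_i=\prod_{j\ne i}W(x_j,\cdot)$, and
\[
Q=\int F+\sum_{i=1}^k\iint F_i(y)F_i(y')W(y,y')\,dy\,dy' .
\]
Multiply $Q$ by $\prod_{i<j}W(x_i,x_j)$ and integrate. Each of the $r$ terms contributes at most $\eta$. So we can fix vertices $x_1,\dots,x_k\in S$ with $Q\le2r\eta/\kappa=O(k\tau)$.

Let $Y_i=\{y:W(x_i,y)<1/2\}$. By (P1), the function $W(x_i,\cdot)$ is within $O(\tau)$ of $1-\one_{Y_i}$ in $L^1$. Hence $|Y_i|\le1/k+O(\tau)$, and the points in no $Y_i$ have measure at most $\int F+O(k\tau)=O(k\tau)$. It follows that the points in two or more of the sets also have measure $O(k\tau)$.

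Let $Y_i'$ be the set of points that lie only in $Y_i$. Then $\int_{Y_i'}(1-F_i)=O(k\tau)$, so the integral of $W$ over $Y_i'\times Y_i'$ is at most $Q+O(k\tau)=O(k\tau)$. By moving sets of total measure $O(k\tau)$ we obtain parts $V_i$ of measure $1/k$ with $\sum_i\int_{V_i\times V_i}W=O(k^2\tau)$. Finally, $\int(1-W)\le h+\theta\le1/k+\tau$ by (P2). So the integral of $1-W$ between different parts is also $O(k^2\tau)$.
\end{proof}

For a vertex $x$, write $g_i=g_i(x)=k\int_{V_i}W(x,y)\,dy$. The next lemma will let us improve the error in Lemma~\ref{lem:stability} to a power of $\eta$.

\begin{lemma}\label{lem:lambda}
$\Lambda\le\max\{e^k,\,3\log(1/\eta)\}$.
\end{lemma}

\begin{proof}
Suppose $\Lambda>e^k$. Let $\delta=e^{-k^{1/6}}$, so that $\theta\le\delta$ and $k^2\varepsilon/\delta^2=o(1)$. Fix a vertex $x$. By Jensen's inequality,
\begin{equation}\label{eq:sumJ}
\sum_iJ(g_i)\le k\bA\le1+\theta .
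\end{equation}
Suppose that every $g_i\ge\delta$. Choose $y_i\in V_i$ independently, with density $kW(x,\cdot)/g_i\le k/\delta$. Then $\E\sum_{i<j}(1-W(y_i,y_j))\le k^2\varepsilon/\delta^2\le1/2$, and so $t_x\ge\frac\kappa2\prod_ig_i$. By~\eqref{eq:sumJ} only $O(1)$ of the $g_i$ are below $v_0$, and by Cauchy--Schwarz the others have $\sum\log(1/g_i)=O(\sqrt k)$. Thus $\theta_x=\lambda t_x\ge e^{k-O(\sqrt k)}$, contradicting Lemma~\ref{lem:upper}.

So each vertex $x$ has an index $i(x)$ with $g_{i(x)}<\delta$. By~\eqref{eq:sumJ}, (P1) and (P2), the other indices have $1-g_j\le\delta^{1/3}$. Suppose that $i(x)=i(x')$. Placing one point in each of the other $k-1$ parts gives
\[
T(x,x')\ge\kappa(1-2k\delta^{1/3}-k^2\varepsilon)\ge\kappa/2 .
\]
Hence $W(x,x')\le\phi(\Lambda/2)$ for almost every such pair. Among any $r$ vertices two have the same index, so $\eta\le\phi(\Lambda/2)\le e^{-\Lambda/3}$.
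\end{proof}

Call a quantity \emph{tiny} if its absolute value is at most $\eta^{\Omega(1)}$, and \emph{moderate} if its absolute value is at most $\eta^{-o(1)}$. We write $\approx$ for equality up to a tiny error, measured in $L^1$ for functions. The product of a tiny quantity and a moderate one is tiny. The functions $J$, $\vt$, $D$, $A$ and $\phi$ are uniformly H\"older continuous, so they preserve $\approx$. We will apply these rules only a bounded number of times in succession.

Since $\eta\le e^{-\Omega(k^{3/2})}$, every quantity of size $e^{O(k)}$ is moderate. By Lemma~\ref{lem:lambda}, so is $\lambda$. Hence $\theta=\lambda\eta$ is tiny, $W\approx W^0$, and $\bA\approx1/k$.

\subsection{Block structure}

We now classify all vertices, including those in sets of tiny measure.

\begin{lemma}\label{lem:types}
We have $\Lambda=\Omega(\log(1/\eta))$. Every vertex $x$ has one of the following types.
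\begin{itemize}
\item Type $i$, for some $1\le i\le k$: $W(x,\cdot)\approx1-\one_{V_i}$.
\item Type $0$: $W(x,\cdot)\approx u_*$.
\end{itemize}
If some vertex has type $0$, then $\Lambda\approx\Lambda_*$.
\end{lemma}

\begin{proof}
In the integral defining $T(x,y)$, replace $W$ by $W^0$ in each factor that does not involve $x$. This changes $T(x,\cdot)$ by at most $k^2\varepsilon$ in $L^1$, and the result equals $\kappa\prod_{j\ne i}g_j$ for $y\in V_i$. By Lemma~\ref{lem:first}(i),
\begin{equation}\label{eq:row}
W(x,\cdot)\approx\sum_ig_i\one_{V_i},\qquad g_i\approx\phi\Big(\Lambda\prod_{j\ne i}g_j\Big).
\end{equation}
Some vertex has $W(x,\cdot)\approx W^0(x,\cdot)$. For that vertex~\eqref{eq:row} gives $\phi(\Lambda)\approx0$, so $\Lambda=\Omega(\log(1/\eta))$ by (P5).

Now let $x$ be any vertex, and assume without loss of generality that $g_1$ is the smallest $g_i$. Since $\vt(\phi(K))=K\phi(K)$, we get from~\eqref{eq:row} that
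\begin{equation}\label{eq:equal}
\vt(g_i)\approx\Lambda\prod_jg_j\qquad\text{for all }i.
\end{equation}
Lemma~\ref{lem:first}(ii) gives $\sum_iA(g_i)\approx1$. By~\eqref{eq:equal} this can be written as
\begin{equation}\label{eq:value}
\sum_{j\ge2}J(g_j)\approx D(g_1)\le g_1 .
\end{equation}
Together with (P1), equations~\eqref{eq:equal} and~\eqref{eq:value} give $kg_1^2(1-g_1)^2=O(g_1+1/k)$. So either $g_1=O(1/k)$ or $1-g_1=O(k^{-1/2})$.

In the first case~\eqref{eq:value} gives $\sum_{j\ge2}(1-g_j)^2=O(1/k)$, and so $\prod_{j\ge2}g_j=\Omega(1)$. Then $g_1\approx0$, by~\eqref{eq:row} and the lower bound on $\Lambda$. A second use of~\eqref{eq:value} gives $g_j\approx1$ for $j\ge2$.

In the second case every $g_j$ lies in $[v_0,1]$, so (P3) and~\eqref{eq:equal} give $g_j\approx g_1$. Then $A(g_1)\approx1/k$, and $g_1\approx u_*$ by (P4). Finally, \eqref{eq:equal} gives $\Lambda\approx\Lambda_*$, since $u_*^{-k}$ is moderate.
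\end{proof}

Let $U_i$ be the set of vertices of type $i$. The $r$ model rows in Lemma~\ref{lem:types} are at mutual $L^1$ distance $\Omega(1/k)$, and $W\approx W^0$. So $|U_0|$ is tiny, and so is $|U_i\triangle V_i|$ for $i\ge1$. If $x,y\in U_i$ with $i\ge1$, then $T(x,y)\approx\kappa$, and hence
\begin{equation}\label{eq:inside}
\lambda T(x,y)\ge\Lambda/2 .
\end{equation}
On $[\Lambda/2,\infty)$ the derivatives of $\phi$ and of $A\circ\phi$ are tiny, by (P4), (P5) and Lemma~\ref{lem:types}.

\begin{lemma}\label{lem:stepfunction}
$W$ is constant almost everywhere on each set $U_i\times U_j$.
\end{lemma}

\begin{proof}
Let $x$ and $x'$ have the same type, and put $\Delta=W(x,\cdot)-W(x',\cdot)$. It suffices to show that $\Delta=0$ almost everywhere. Let $F_v=W(x',\cdot)+v\Delta$. Differentiating along this segment gives $T(x,\cdot)-T(x',\cdot)=M\Delta$, where $M$ is the integral operator with kernel
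\[
M(y,y')=(k-1)W(y,y')\int_0^1\!\!\int\prod_{l=1}^{k-2}F_v(y_l)W(y,y_l)W(y',y_l)\prod_{l<m}W(y_l,y_m)\,dy_1\cdots dy_{k-2}\,dv .
\]
Define $M^0$ by replacing $W$ with $W^0$ and $F_v$ with the model row. Both kernels take values in $[0,k]$ and $M\approx M^0$, so $\|M-M^0\|_2$ is tiny.

Suppose first that the type is $i\ge1$. Lemma~\ref{lem:first}(i) gives $|\Delta|\le O(\lambda)|M\Delta|\le O(\lambda k)\|\Delta\|_2$ almost everywhere. On $U_i$ this bound improves by a tiny factor, by~\eqref{eq:inside}. As $|V_i\setminus U_i|$ is tiny, $\|\Delta\one_{V_i}\|_2$ is a tiny multiple of $\|\Delta\|_2$. Next, $M^0(y,y')=0$ when $y,y'\notin V_i$, because $W^0$ has no $K_k$ outside $V_i$. Hence
\[
\|\Delta\one_{V_i^c}\|_2\le O(\lambda)\big(\|M-M^0\|_2\|\Delta\|_2+k\|\Delta\one_{V_i}\|_2\big),
\]
which is also a tiny multiple of $\|\Delta\|_2$. So $\Delta=0$.

Suppose now that the type is $0$. Then $M^0=k\kappa u_*^{k-2}W^0$, and $\langle\Delta,W^0\Delta\rangle\ge-\|\Delta\|_2^2/k$. Since $J''\ge\gamma$,
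\[
\gamma\|\Delta\|_2^2\le\big\langle\Delta,\,J'(W(x,\cdot))-J'(W(x',\cdot))\big\rangle=-\lambda\langle\Delta,M\Delta\rangle\le\big(\Lambda u_*^{k-2}+o(1)\big)\|\Delta\|_2^2 .
\]
But $\Lambda u_*^{k-2}\approx\vt(u_*)/u_*^2=O(k^{-1/2})$, so again $\Delta=0$.
\end{proof}

It remains to show that the $k$ large parts play identical roles.

\begin{proposition}\label{prop:blocks}
Every non-constant minimizer has the form $B(a,b,u,z,\zeta)$ with $a$, $1-b$ and $\zeta$ tiny. If $\zeta>0$, then $u\approx u_*$ and $\Lambda\approx\Lambda_*$.
\end{proposition}

\begin{proof}
Let $\alpha_i=|U_i|$, and let $W_{ij}$ and $T_{ij}$ be the values of $W$ and $T$ on $U_i\times U_j$. If $\alpha_0=0$, ignore everything that carries the index $0$. For distinct $i,j\ge1$ we know that
\[
\alpha_0\approx0,\qquad\alpha_i\approx1/k,\qquad W_{ii}\approx0,\qquad W_{ij}\approx1,\qquad W_{0i}\approx u_* .
\]
Each $T_{ij}$ is a polynomial in the parameters $(\alpha_l)$ and $(W_{lm})$. Its first and second partial derivatives are $k^{O(1)}$ whenever $(\alpha_l)$ is a probability vector and all $W_{lm}\in[0,1]$.

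Permuting the labels $1,\dots,k$ gives a second parameter vector. It satisfies the equations of Lemma~\ref{lem:first}(i) and (ii) with the same $\lambda$ and $\bA$. Let $\nabla$ denote the change in a quantity between the two vectors, and let $d$ be the largest absolute change in a parameter. Call a change \emph{negligible} if it is a tiny multiple of $d$. We show that the change in every parameter is negligible, which forces $d=0$. Clearly $\nabla\alpha_0=\nabla W_{00}=0$. Let $i,j\ge1$ be distinct.

First, $W_{ii}=\phi(\lambda T_{ii})$ with $\lambda T_{ii}\ge\Lambda/2$, so $\nabla W_{ii}$ and $\nabla A(W_{ii})$ are negligible.

Second, by the pigeonhole principle every monomial of $T_{ij}$ contains $\alpha_0$ or some $W_{ll}$ with $l\ge1$. On the segment between the two vectors, the derivatives of $T_{ij}$ in all other parameters are therefore tiny. So $\nabla T_{ij}$ and $\nabla W_{ij}$ are negligible.

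Third, take differences in the identity $\sum_l\alpha_lA(W_{il})=\bA$. We have $A(W_{ii})\approx1$, $A(W_{ij})\approx0$ and $\alpha_0\approx0$, and $A$ is $O(1)$-Lipschitz on $[1/2,1]$. So $\nabla\alpha_i$ is negligible.

Finally, let $e_i=\nabla W_{0i}$. On the segment, $\partial T_{0i}/\partial W_{0j}\approx\kappa u_*^{k-2}$ and $\partial T_{0i}/\partial W_{0i}\approx0$. Thus $\lambda\nabla T_{0i}$ differs from $\Lambda u_*^{k-2}\sum_{j\ne i}e_j$ by a negligible amount. Up to a tiny multiple of $d^2$, we obtain
\[
\gamma\sum_ie_i^2\le\sum_ie_i\nabla J'(W_{0i})=-\lambda\sum_ie_i\nabla T_{0i}\le\Lambda u_*^{k-2}\sum_ie_i^2 .
\]
Since $\Lambda u_*^{k-2}=O(k^{-1/2})$, each $e_i$ is negligible.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We now solve the first-order conditions for $B=B(a,b,u,z,\zeta)$. Let $T_a,T_b,T_u,T_z$ be the values of the kernel $T$ of $B$ on the four kinds of blocks. These and $t=t(B)$ are polynomials in the five parameters, with first and second partial derivatives $k^{O(1)}$ on $[0,1]^5$. We use three further facts.
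\begin{itemize}
\item When $a=\zeta=0$, both $t$ and $T_b$ vanish.
\item When $\zeta=0$, none of the five polynomials depends on $z$.
\item When $(a,b,\zeta)=(0,1,0)$, we have $T_a=\kappa$, $T_u=\kappa u^{k-1}$, $T_z=k\kappa u^{2k-2}$ and $\partial_\zeta t=r\kappa u^k$.
\end{itemize}
By Lemma~\ref{lem:first}, a minimizer of this form satisfies
\begin{equation}\label{eq:S1}
a=\phi(\lambda T_a),\qquad b=\phi(\lambda T_b).
\end{equation}
If $\zeta>0$, it also satisfies
\begin{equation}\label{eq:S2}
\begin{gathered}
u=\phi(\lambda T_u),\qquad z=\phi(\lambda T_z),\\
(1-2\zeta)A(u)+\zeta A(z)=(1-\zeta)\frac{A(a)+(k-1)A(b)}k .
\end{gathered}
\end{equation}
Conversely, these equations make $\int J(B)+\frac\lambda Nt(B)$ stationary in the parameters. So along a differentiable curve of solutions, either of~\eqref{eq:S1} with $\zeta=0$ or of both systems,
\begin{equation}\label{eq:envelope}
d\Big(\int J(B)\Big)=-\frac\lambda N\,dt .
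\end{equation}

Put $\varrho=e^{-k^{5/4}}$. Every tiny quantity in Proposition~\ref{prop:blocks} is smaller than $\varrho$, and $e^{O(k)}$ times any fixed positive power of $\varrho$ tends to $0$. Below, $e^{O(k)}$ denotes a quantity of at most that absolute value.

\begin{lemma}\label{lem:branch1}
Let $\zeta=0$. For each $a\in(0,\varrho]$ there is a unique solution $(b,\lambda)$ of~\eqref{eq:S1} with $b\in[1-k^{-3},1]$. It is analytic in $a$, and along this curve
\[
1-b=e^{O(k)}\vt(a),\qquad\frac{db}{da}=e^{O(k)}\log\frac1a,\qquad\frac{dt}{da}\sim\frac{r\kappa}2,
\]
\[
\lambda=\Theta\Big(\frac{\log(1/a)}\kappa\Big),\qquad\frac{d\lambda}{da}=-\Theta\Big(\frac1{a\kappa}\Big).
\]
\end{lemma}

\begin{proof}
In this range $T_a=\kappa b^{N-1}+O(k^2a)\sim\kappa$. Also $T_b=aR$, where the polynomial $R\ge0$ and its first derivatives are $k^{O(1)}$. The system~\eqref{eq:S1} is equivalent to
\[
\lambda=-J'(a)/T_a,\qquad b=\phi\big(\vt(a)R/T_a\big).
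\]
The argument of $\phi$ and its derivative in $b$ are $e^{O(k)}\vt(a)=o(k^{-3})$. So the second equation is a contraction on $[1-k^{-3},1]$. The analytic implicit function theorem, with $\vt'(a)=O(\log(1/a))$, gives the claims about $b$. The remaining claims follow from $\partial_at=\frac r2T_a$, from $\partial_bt=O(k^2T_b)$, and from
\[
\frac{d\lambda}{da}=-\frac{J''(a)}{T_a}+e^{O(k)}\log^2\frac1a .\qedhere
\]
\end{proof}

Let $\cQ$ be the box of all $(a,b,u,\lambda,z)$ with
\[
\phi(2\Lambda_*)\le a\le\phi(\Lambda_*/2),\qquad0\le1-b\le\varrho^{1/2},\qquad|u-u_*|\le\varrho^{1/3},
\]
\[
|\lambda-\Lambda_*/\kappa|\le\varrho^{1/4},\qquad1/2\le z\le1 .
\]

\begin{lemma}\label{lem:branch2}
For each $\zeta\in[0,\varrho]$, the equations~\eqref{eq:S1} and~\eqref{eq:S2} have a unique solution in $\cQ$. It is analytic in $\zeta$, and along this curve $d\lambda/d\zeta=e^{O(k)}$ and $dt/d\zeta\sim r\kappa u_*^k$.
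\end{lemma}

\begin{proof}
The solutions are the fixed points of the map that sends $(a,b,u,\lambda,z)$ to
\[
\left(\phi(\lambda T_a),\ \phi(\lambda T_b),\ A^{-1}\Big(\frac{(1-\zeta)(A(a)+(k-1)A(b))/k-\zeta A(z)}{1-2\zeta}\Big),\ \frac{-J'(u)}{T_u},\ \phi(\lambda T_z)\right).
\]
On $\cQ$, both $a$ and $1-A(a)$ are at most $\varrho$, by~\eqref{eq:ustar}. We have $\lambda T_a\sim\Lambda_*$ and $\lambda T_b=e^{O(k)}\varrho$. The argument of $A^{-1}$ is $1/k+O(\varrho^{1/2})$, and $A^{-1}$ is $O(k)$-Lipschitz. The fourth coordinate is $\Lambda_*/\kappa+e^{O(k)}\varrho^{1/3}$. Lastly, $\lambda T_z\sim k\vt(u_*)u_*^{k-2}=o(1)$. So the map sends $\cQ$ into itself.

All its partial derivatives, including those in $\zeta$, are $e^{O(k)}$; here we use $|A'(a)|=O(\Lambda_*)$. With the variables in the order above, the entries of the Jacobian on or above the diagonal are $e^{O(k)}\varrho$. In the first row this holds because $|\phi'(\lambda T_a)|=O(\varrho)$. In the second it holds because $T_b$ vanishes when $a=\zeta=0$. The third coordinate does not involve $u$ or $\lambda$, the fourth does not involve $\lambda$, and no coordinate depends on $z$ when $\zeta=0$.

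Choose $1\le H=e^{O(k)}$ so that all entries are at most $H$ in absolute value, and those on or above the diagonal are at most $H\varrho$. The map is then a $\frac12$-contraction in the norm $\|x\|=\max_{i\le5}(10H)^{-i}|x_i|$. So it has a unique fixed point, which is analytic in $\zeta$ with derivative $e^{O(k)}$.

The first equation now gives $da/d\zeta=e^{O(k)}\varrho$. The partial derivatives of $t$ in $b$, $u$ and $z$ are $k^{O(1)}\varrho$, since $t$ vanishes when $a=\zeta=0$. Hence $dt/d\zeta=\partial_\zeta t+e^{O(k)}\varrho\sim r\kappa u_*^k$.
\end{proof}

Let $a_2$ and $u_2$ be the values of $a$ and $u$ at $\zeta=0$ in Lemma~\ref{lem:branch2}. Let $\eta_2$ and $\eta_3$ be the clique densities at $\zeta=0$ and $\zeta=\varrho$. The solution at $\zeta=0$ also lies on the curve of Lemma~\ref{lem:branch1}, so $\eta_2\sim r\kappa a_2/2$. Since $\log(1/a_2)=\Theta(\Lambda_*)$, equation~\eqref{eq:ustar} and Lemma~\ref{lem:branch2} give
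\begin{equation}\label{eq:eta23}
\log\log(1/\eta_2)\sim\beta_p\sqrt k,\qquad\log(1/\eta_3)\sim k^{5/4}.
\end{equation}

Follow the curve of Lemma~\ref{lem:branch1} for $0<a\le a_2$, and then the curve of Lemma~\ref{lem:branch2}. The clique density increases strictly, so for each $\eta\in(0,\eta_3]$ we meet exactly one graphon $B_\eta$ with $t(B_\eta)=\eta$. Let $\lambda(\eta)$ be its multiplier and $\Psi(\eta)$ its cost. By the two lemmas and~\eqref{eq:envelope},
\begin{equation}\label{eq:Psi}
\Psi(\eta)=\frac1k+O(\varrho^{1/2}),\qquad\Psi(0+)=\frac1k,\qquad\Psi'(\eta)=-\frac{\lambda(\eta)}N .
\end{equation}

\begin{lemma}\label{lem:unique}
If~\eqref{eq:Phi} has a non-constant minimizer $W$ at $\eta\in(0,1)$, then $\eta\le\eta_3$ and $W=B_\eta$.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{prop:blocks}. Suppose that $\zeta>0$. Then $\lambda T_a\sim\Lambda_*$ and $\lambda T_z=o(1)$, so the parameters of $W$ lie in $\cQ$. The claim follows from Lemma~\ref{lem:branch2}.

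If $\zeta=0$, then $W$ lies on the curve of Lemma~\ref{lem:branch1}, and we must show that $a\le a_2$. Along that curve let $P=t(K_k,B(a,b))\sim\kappa$, and put
\[
G(a)=kJ(u_2)+\lambda u_2^kP-A(a)-(k-1)A(b).
\]
When $\zeta=0$ we have $T_u=u^{k-1}P$. So~\eqref{eq:S2} gives $\lambda u_2^kP=\vt(u_2)$ at $a=a_2$, and then $G(a_2)=0$. By Lemma~\ref{lem:branch1},
\[
G'(a)=-\Theta(u_2^k/a)+e^{O(k)}\log^2(1/a)<0\qquad\text{on }(0,\varrho].
\]
Lemma~\ref{lem:first}(iii) with $v=u_2$ says that $G(a)\ge0$ for a minimizer. Hence $a\le a_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C(\eta)=J(\eta^{1/N})$ be the cost of the constant graphon. By Lemma~\ref{lem:unique}, the constant is the only minimizer for $\eta>\eta_3$. For $\eta\le\eta_3$, the minimizers are whichever of the constant and $B_\eta$ have the least cost.

Let $I$ be the interval on which $1/(2k)\le C(\eta)\le2/k$. On $I$ we have $\eta=e^{-\Theta(k^{3/2})}$, so $I\subset(\eta_2,\eta_3)$ by~\eqref{eq:eta23}. By~\eqref{eq:Psi}, we have $C>\Psi$ up to the left endpoint of $I$, and $C<\Psi$ from its right endpoint onward. On $I$,
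\[
C'(\eta)=-\frac{\vt(\eta^{1/N})}{N\eta}=-e^{\Theta(k^{3/2})},\qquad|\Psi'(\eta)|\le e^{O(k)} .
\]
So $C$ and $\Psi$ cross at exactly one point $\eta_1$, and their derivatives differ there. This proves Parts 1--3 and the statement about $\eta_1$ in Part 4. Since $C(\eta_1)\sim1/k$, we have $\log(1/\eta_1)\sim N\beta_pk^{-1/2}$. With~\eqref{eq:eta23}, this proves Part 5.

Analyticity away from $\eta_1$ and $\eta_2$ follows from Lemmas~\ref{lem:branch1} and~\ref{lem:branch2}. At $\eta_2$ the function $\Phi_p'=-\lambda(\eta)/N$ is continuous. The right derivative of $\lambda(\eta)$ there is $e^{O(k)}$. The left derivative has absolute value $\Theta(1/(a_2r\kappa^2))$, which is at least $\exp(e^{\Omega(\sqrt k)})$. So $\Phi_p''$ jumps at $\eta_2$.
\end{proof}

\section{Probabilities and Conditional Structure}\label{sec:prob}

We now fix $r$ and let $n\to\infty$. By Tur\'an's theorem $\Phi_p(0)=1/k$, and this is attained by $B(0,1)$. So Theorem~\ref{thm:main} and~\eqref{eq:Psi} show that $\Phi_p$ is continuous and strictly decreasing on $[0,1]$, with $\Phi_p(1)=0$. It also depends continuously on $p$ in the uniform norm, because $J_p$ does.

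Besides~\eqref{eq:meanfield}, we use two known results, each for fixed $\eta\in[0,1)$. Janson and Warnke~\cite{JW} proved that if $\mu\to\infty$ and $p\ll n^{-2/(r+1)}$, then
\begin{equation}\label{eq:JW}
-\log\Pro[X\le\eta\mu]=(1+o(1))\,\mu\,\psi_\eta(1).
\end{equation}
Kwan and Pham~\cite[Corollary 1.2]{KP} proved that if $pn^{2/(r+1)}\to c\in(0,\infty)$, then
\begin{equation}\label{eq:KP}
-\frac{\log\Pro[X\le\eta\mu]}{\binom n2p}\longrightarrow\min_W\Big\{\int J_0(W)+\frac{2c^{N-1}}{r!}\psi_\eta(t(W))\Big\},
\end{equation}
where the minimum is over all graphons.

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Let $m=\binom n2I_p(0)$. The function $\psi_\eta$ is nondecreasing, and every value of $\Phi_p$ is attained by some $B(a,b,u,z,\zeta)$. So the minimum in~\eqref{eq:rate} equals
\[
R_n=\min_{\eta\le t\le1}\big\{m\,\Phi_p(t)+\mu\,\psi_\eta(t)\big\}.
\]
By passing to subsequences, we may assume that $p$ converges and that $pn^{2/(r+1)}\to c\in[0,\infty]$.

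If $c=0$, then $\mu/m\to0$. The optimal $t$ tends to $1$, so $R_n\sim\mu\psi_\eta(1)$, and~\eqref{eq:JW} applies. If $0<c<\infty$, then $m\sim\binom n2p$ and $\mu/m\to2c^{N-1}/r!$. So $R_n/m$ tends to the right side of~\eqref{eq:KP}.

If $c=\infty$, then $\mu/m\to\infty$. The optimal $t$ tends to $\eta$, and $R_n\sim m\Phi_p(\eta)$. For $\eta>0$ we apply~\eqref{eq:meanfield}. That formula extends from constant $p$ to sequences with a positive limit, by monotone coupling and the continuity of $\Phi_p(\eta)$. For $\eta=0$, an upper bound on the probability follows by letting $\eta\downarrow0$ in~\eqref{eq:meanfield}. The matching lower bound is the probability that no edge lies inside a part of a fixed balanced $k$-partition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
It is known that the cut distance from $W_G/p$ to the set of minimizers of~\eqref{eq:Phi} tends to $0$ in probability. In the sparse range this is a theorem of Chin~\cite{Chin}. For constant $p$ it follows from~\cite[Theorem 3.1]{CV}. That theorem requires the rate function to have the same infimum over the event and over its interior, which holds because $\Phi_p$ is continuous. By Theorem~\ref{thm:main}, the set of minimizers is $\{W\}$.
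\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
We use the results of Section~\ref{sec:main} with $p=0$, and asymptotic notation again refers to $k\to\infty$. Put $L=c^{N-1}/(r-2)!$, so that $2c^{N-1}/r!=L/N$. By~\eqref{eq:KP} and Lemma~\ref{lem:unique}, $f=\min\{f_1,f_2\}$, where
\[
f_1(L)=\min_{0\le q\le1}\Big\{J_0(q)+\frac LNq^N\Big\},\qquad f_2(L)=\inf_{0<t\le\eta_3}\Big\{\Psi(t)+\frac LNt\Big\}.
\]
By~\eqref{eq:Psi}, $f_2=1/k+O(\varrho^{1/2})$ for all $L$. The first minimum is attained at the unique $q\in(0,1)$ with $Lq^N=\vt(q)$. So $f_1=J_0(q)+\vt(q)/N$ is analytic, and it increases from $0$ to $1$ with $f_1'=q^N/N$.

Any crossing of $f_1$ and $f_2$ lies in the interval where $1/(2k)\le f_1\le2/k$. On this interval $q^N=e^{-\Theta(k^{3/2})}>\eta_2$ and $L=e^{\Theta(k^{3/2})}>1/\varrho$.

Suppose that $L>1/\varrho$. On $[\eta_2,\eta_3]$ we have $\lambda(t)\le e^{O(k)}<L$. On $(0,\eta_2]$ the function $\lambda(t)$ has negative derivative and tends to $\infty$ at $0$. By~\eqref{eq:Psi}, the infimum defining $f_2$ is attained at the unique $t<\eta_2$ with $\lambda(t)=L$, where $B_t$ has the form $B(a,b)$. So $f_2$ is analytic for $L>1/\varrho$, with $f_2'=t/N<\eta_2/N$.

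Hence $f_1$ and $f_2$ cross at exactly one point $L_*$, and $f_1'(L_*)>f_2'(L_*)$. At this point $J_0(q)\sim1/k$, so $\log L_*\sim N\sqrt{2/k}$. Since $\log(r-2)!=o(k^{3/2})$, the corresponding value $c_*$ satisfies $\log c_*\sim\sqrt{2/r}$.
\end{proof}

\end{document}
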